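\documentclass[10pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\len}{{\rm Len}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator*{\essinf}{ess\,inf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Density of Lipschitz functions in norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the density in energy of Lipschitz functions in $N^{1,p}(X)$, $1\leq p<\infty$, can be upgraded to density in norm. It cannot always be upgraded, even if $X$ is compact and geodesic. This answers a question of Eriksson-Bique. We give a necessary and sufficient pointwise condition for a function to be a norm limit of Lipschitz functions. For a Banach space $E$, we show that density in norm holds for all measures on all closed separable subsets of $E$ if and only if both $E$ and $E^*$ have the Radon--Nikod\'ym property.

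We also find the exact loss of energy in approximating maps into a Banach space $V$. There is never any loss precisely when $V^*$ is an $L^1$-space. For the Euclidean plane the optimal factor is $4/\pi$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns Lipschitz approximation in the Newton--Sobolev space $N^{1,p}(X)$ of \cite{Sha}. Throughout, $p\in[1,\infty)$, and a \emph{metric measure space} is a complete separable metric space $X$ with a Radon measure $\mu$ that is positive and finite on balls. We write $g_f$ for the minimal $p$-weak upper gradient of $f$, $\lip_a[f]$ for the asymptotic Lipschitz constant, and $\LIP_b(X)$ for the Lipschitz functions with bounded support. Definitions are recalled in Section \ref{sec:approx}.

A sequence $f_i$ converges to $f$ \emph{in energy} if $f_i\to f$ and $g_{f_i}\to g_f$ in $L^p(X)$. It converges \emph{in norm} if $f_i\to f$ and $g_{f-f_i}\to0$ in $L^p(X)$. Our starting point is the following theorem of Eriksson-Bique \cite[Theorem 1.1]{EB}. The case $p>1$ is due to Ambrosio, Gigli and Savar\'e \cite{AGS}.

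\begin{theoremA}
If $X$ is a metric measure space and $f\in N^{1,p}(X)$, then there are $f_i\in\LIP_b(X)$ such that $f_i\to f$, $g_{f_i}\to g_f$ and $\lip_a[f_i]\to g_f$ in $L^p(X)$.
\end{theoremA}

It is asked in \cite{EB}, and again in \cite{EBP} and \cite[Section 7.2.2]{AILP}, whether the convergence can always be taken in norm. We show that it cannot, and we identify what is true instead.

Define the \emph{Lipschitz defect} of $f\in N^{1,p}(X)$ by
\[
\delta_f:=\essinf_{w\in\LIP_b(X)} g_{f-w}.
\]
Thus $0\leq\delta_f\leq g_f$, and no $w\in\LIP_b(X)$ makes $g_{f-w}$ smaller than $\delta_f$ on a set of positive measure. For functions $a_i$ and $b$, we write $a_i\leq b+o(1)$ if $(a_i-b)_+\to0$ in $L^p(X)$. Our first result gives convergence in energy together with convergence in norm on the largest set where the latter is possible.

\begin{theorem}\label{thm:defect}
Let $X$ be a metric measure space and $f\in N^{1,p}(X)$.
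\begin{enumerate}
\item There are $f_i\in\LIP_b(X)$ which converge to $f$ in energy and satisfy
\[\lim_{i\to\infty}\int_{\{\delta_f=0\}}g_{f-f_i}^p\,d\mu=0.\]
\item There are $f_i\in\LIP_b(X)$ with $f_i\to f$ in $L^p(X)$ and $g_{f-f_i}\leq2\delta_f+o(1)$.
\end{enumerate}
In particular, $f$ is in the norm closure of $\LIP_b(X)$ if and only if $\delta_f=0$ almost everywhere. The constant $2$ in {\rm(2)} cannot be lowered in general.
\end{theorem}

Our main result decides which ambient Banach spaces force the defect to vanish. Banach spaces are real and non-zero, and RNP stands for the Radon--Nikod\'ym property. A \emph{modulus} is a non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\lim_{r\to0}\omega(r)=0$.

\begin{theorem}\label{thm:main}
Let $E$ be a Banach space.
\begin{enumerate}
\item Suppose that $E$ and $E^*$ have the RNP. Let $X$ be a metric measure space and $f\in N^{1,p}(X)$. Then $\delta_f=0$ almost everywhere on each Borel subset of $X$ that admits a bi-Lipschitz embedding into $E$. If $X$ is isometric to a subset of $E$, then there are $f_i\in\LIP_b(X)$ with
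\[
f_i\to f,\qquad g_{f-f_i}\to0,\qquad \lip_a[f_i]\to g_f\qquad\text{in }L^p(X).
\]
\item Suppose that $E$ or $E^*$ fails the RNP. Then there is $c>0$ with the following property. For every modulus $\omega$ there are a compact set $X\subset E$, a probability measure $\mu$ with support $X$, and a continuous $f:X\to\R$ with upper gradient $1$, such that
\[
\int_X g_{f-u}\,d\mu\geq c/2
\]
whenever $u\in N^{1,p}(X)$ satisfies $|u(x)-u(y)|\leq M\omega(\|x-y\|)$ for some $M$ and all $x,y\in X$.
\end{enumerate}
Hence $\LIP_b(X)$ is dense in norm in $N^{1,p}(X)$ for all metric measure spaces $X\subset E$ if and only if $E$ and $E^*$ have the RNP.
\end{theorem}

Part (1) applies for every $p\in[1,\infty)$ to reflexive spaces, and also to non-reflexive ones such as the James space. Part (2) applies to $\ell_1$ and $c_0$. With $\omega(r)=1/\log(e+1/r)$ it shows that not even the H\"older functions need be dense. Continuous functions are always dense in norm \cite{EBP}, so that theorem admits no quantitative version in terms of a prescribed modulus.

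\begin{remark}\label{rmk:torus}
Here is a short counterexample which is also geodesic. Let $X$ be the product of circles $S_n$ of length $2^{-n}$, $n\geq1$, with the sum of the arc-length metrics and the Haar probability measure $m$. Let $I_n\subset S_n$ be a closed arc of length $4^{-n}$. Take a continuous $\varphi_n:S_n\to[0,2^{-n}]$ with slope $1$ off $I_n$ and constant slope on $I_n$. Put
\[
f(x)=\sum_n\varphi_n(x_n),\qquad g(x)=\sup_n\lip_a[\varphi_n](x_n),\qquad d\mu=e^{1-g}\,dm.
\]
By the Borel--Cantelli lemma $g<\infty$ almost everywhere, so $\mu$ is equivalent to $m$, and $g\in L^p(\mu)$. The function $g$ is an upper gradient of each partial sum, and hence of $f$.

On $Y=\prod_n(S_n\setminus I_n)$ we have $\mu=m$, and $m(Y)=\prod_n(1-2^{-n})>1/4$. Let $u$ be $L$-Lipschitz and let $\rho$ be an upper gradient of $f-u$. Along a copy of the arc $S_n\setminus I_n$, the function $f$ changes by the length $2^{-n}-4^{-n}$ of the arc, while $u$ changes by at most $L4^{-n}$. By Fubini's theorem, $\int_Y\rho\,d\mu\geq m(Y)(1-L/(2^n-1))$ for every $n$. Thus $\int g_{f-u}\,d\mu>1/4$ for every Lipschitz $u$.
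\end{remark}

The proof of Theorem \ref{thm:main} also answers a second question from \cite[Section 7.2.2]{AILP}.

\begin{corollary}\label{cor:james}
There is a compact metric measure space $X$ such that $N^{1,p}(X)$ is separable and not reflexive for every $p\in[1,\infty)$.
\end{corollary}

Finally, we extend Theorem A to maps into a Banach space $V$. Let $\lambda(V)\in[1,\infty]$ be the infimum of all $\lambda$ with the following property: if $F\subset G$ are finite-dimensional normed spaces, then every linear $T:F\to V$ has a linear extension $G\to V$ of norm at most $\lambda\|T\|$. By \cite[Theorem 6.1]{Lin}, $\lambda(V)=1$ if and only if $V^*$ is isometric to an $L^1$-space. Examples are $c_0$, $\ell_\infty$ and $C(K)$. For finite-dimensional $V$, the number $\lambda(V)$ is the absolute projection constant. In particular $\lambda(\ell_2^2)=4/\pi$ and $\lambda(\ell_2)=\infty$; see \cite{Gru}.

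\begin{theorem}\label{thm:target}
Let $V$ be a Banach space.
\begin{enumerate}
\item Suppose that $\lambda(V)<\infty$. If $X$ is a metric measure space and $f\in N^{1,p}(X;V)$, then there are $f_i\in\LIP_b(X;V)$ with $f_i\to f$ in $L^p(X;V)$ and $\lip_a[f_i]\leq\lambda(V)g_f+o(1)$.
\item There are a compact metric measure space $X$ with $\mu(X)=1$ and a continuous $f:X\to V$ with upper gradient $1$, such that
\[
\liminf_{i\to\infty}\int_X g_{f_i}\,d\mu\geq\lambda(V)
\]
for all Lipschitz maps $f_i:X\to V$ with $f_i\to f$ in $L^1(X;V)$.
\end{enumerate}
Hence Theorem A holds for $V$-valued maps on all metric measure spaces if and only if $V^*$ is isometric to an $L^1$-space.
\end{theorem}

Garc\'ia-Bravo, Ikonen and Zhu \cite[Theorem 1.8]{GIZ} proved density in energy for targets with the metric approximation property, assuming that real-valued Lipschitz functions are dense in norm. They expected real-valued density in energy to be a sufficient hypothesis. Theorem \ref{thm:target} shows that it is not, already for the Euclidean plane.

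\subsection{Approximation scheme}

Density in norm was first proved under a doubling condition and a Poincar\'e inequality \cite{Che,Sha}. For $p>1$, Ambrosio, Colombo and Di Marino \cite{ACD} observed that it follows from Theorem A whenever $N^{1,p}(X)$ is reflexive, and they proved reflexivity for metrically doubling spaces. Reflexivity also holds, again for $p>1$, on weighted reflexive Banach spaces; see \cite{Sav,PR}. Eriksson-Bique and Soultanis \cite[Theorem 1.9]{EBS} obtained density in norm for all $p\geq1$ on spaces with a $p$-weak differentiable structure, which include spaces of finite Hausdorff dimension. These results rest on reflexivity or on finite-dimensional charts.

We need neither of these. Suppose that $g_{f-w}$ is small on a compact set, where $w$ is Lipschitz. We apply Theorem A to $f-w$ and add $w$ back. The result approximates $f$ in $L^p(X)$ everywhere, and its gradient error is small on that set. Approximations of this kind can be glued by a partition of unity, since the errors from the cut-off functions tend to zero. This proves Theorem \ref{thm:defect}.

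To find the functions $w$, we construct a differential of $f$ along almost every curve, as in \cite{EBS}, but with values in $E^*$. The RNP of $E$ gives velocities of curves. The RNP of $E^*$ makes the differential separably valued, and hence nearly constant on each of countably many pieces. On each piece we take $w$ to be linear.

The counterexamples use families of curves which are almost closed at smaller and smaller scales. A Lipschitz function hardly changes along such curves, but a Sobolev function can. A similar mechanism occurs in classical examples on Euclidean domains; see \cite{OF}. Here infinitely many independent directions allow each scale to occupy a fixed proportion of the measure. Products of intervals were used in \cite{ACD} to show that reflexivity can fail.

We borrow several ideas from Banach space theory. The tree in Section \ref{sec:dual} is a simple form of Stegall's construction \cite{Ste}. Lemma \ref{lem:HM} is a variant of a lemma of Huff and Morris \cite{HM}. Repeated zigzagging in a non-dentable set is the usual way to produce non-differentiable curves; see \cite[Chapter 5]{BL}. The averaging of derivatives in Section \ref{sec:target} follows Lindenstrauss's linearization of Lipschitz retractions \cite{Lin2}.

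\subsection{Further questions}

We do not know whether a Poincar\'e inequality, without any doubling assumption, implies density in norm. Nor do we have a purely metric description of the spaces $X$ on which density in norm holds for every measure. One may also ask for a version of Theorem \ref{thm:main} for $V$-valued maps. Remark \ref{rmk:hilbert} shows that the answer must depend on $V$.

\vskip.3cm
\noindent\textbf{Outline:} Section \ref{sec:approx} proves the approximation statements. Section \ref{sec:sharp} proves Theorems \ref{thm:main}(2) and \ref{thm:target}(2), Corollary \ref{cor:james}, and the optimality of the constant $2$.

\section{Proof of Approximation}\label{sec:approx}

\subsection{Preliminaries}

A Borel function $g:X\to[0,\infty]$ is an \emph{upper gradient} of $f:X\to V$ if
\[
\|f(\gamma(b))-f(\gamma(a))\|\leq\int_\gamma g\,ds
\]
for all rectifiable curves $\gamma:[a,b]\to X$. It is a \emph{$p$-weak upper gradient} if this holds for $p$-a.e.\ curve, that is, outside a family of zero $p$-modulus. The space $N^{1,p}(X;V)$ consists of the maps in the Bochner space $L^p(X;V)$ with an upper gradient in $L^p(X)$. Its norm is $(\|f\|_p^p+\|g_f\|_p^p)^{1/p}$. We write $\LIP[f](A)$ for the Lipschitz constant of $f|_A$, and $\lip_a[f](x)=\lim_{r\to0}\LIP[f](B(x,r))$. If $f$ is Lipschitz, then $\lip_a[f]$ is an upper semicontinuous upper gradient of $f$.

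We use the following facts from \cite[Chapters 5--7]{HKST}. In this section curves are parametrized by arc length.
\begin{enumerate}
\item[(a)] $g_f$ is a limit in $L^p(X)$ of upper gradients of $f$.
\item[(b)] A function $f\in N^{1,p}(X)$ is absolutely continuous along $p$-a.e.\ curve $\gamma$, and $|(f\circ\gamma)'|\leq g_f\circ\gamma$ almost everywhere. A given null set meets $p$-a.e.\ curve in zero length. A given function which is $p$-integrable on balls is integrable along $p$-a.e.\ curve.
\item[(c)] $g_{\psi f}\leq|\psi|g_f+\LIP[\psi](X)|f|$ for bounded Lipschitz $\psi$.
\item[(d)] If $f_i,f\in N^{1,p}(X;V)$, $f_i\to f$ in $L^p(X;V)$, and $g_{f_i}\to g$ weakly in $L^p(X)$, then $g_f\leq g$.
\end{enumerate}

We also need three characterizations; see \cite[Chapter 5]{BL} and \cite{DU,Ste}. A Banach space $E$ has the RNP if and only if every Lipschitz curve in $E$ is differentiable almost everywhere. This holds if and only if every non-empty closed bounded convex set $K\subset E$ has slices of arbitrarily small diameter. Here a \emph{slice} is a non-empty set $\{y\in K:\phi(y)>\alpha\}$ with $\phi\in E^*$. Finally, $E^*$ has the RNP if and only if every separable subspace of $E$ has a separable dual.

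The first lemma is a version of one in \cite{EB}.

\begin{lemma}\label{lem:energy}
Let $f_i,f\in N^{1,p}(X;V)$ with $f_i\to f$ in $L^p(X;V)$. If $g_{f_i}\leq g_i\leq g_f+o(1)$, then $g_{f_i}\to g_f$ and $g_i\to g_f$ in $L^p(X)$.
\end{lemma}

\begin{proof}
Put $m_i=\min\{g_{f_i},g_f\}$, so that $g_{f_i}-m_i\to0$ in $L^p(X)$. The order interval $[0,g_f]$ is weakly sequentially compact in $L^p(X)$, also for $p=1$. By (d), every weak subsequential limit of $m_i$ is at least $g_f$. Hence $m_i\to g_f$ weakly, and
\[
\int(g_f-m_i)^p\,d\mu\leq\int g_f^{p-1}(g_f-m_i)\,d\mu\to0.
\]
The claim follows since $m_i\leq g_{f_i}\leq g_i\leq g_f+o(1)$.
\end{proof}

\subsection{Gluing approximations}

\begin{lemma}\label{lem:glue}
Let $f\in N^{1,p}(X)$, let $K_1,\dots,K_m\subset X$ be disjoint compact sets, and let $w_1,\dots,w_m\in\LIP_b(X)$. Put $K_0=X\setminus\bigcup_{j\geq1}K_j$ and $w_0=0$. Then there are $u_i\in\LIP_b(X)$ with $u_i\to f$ in $L^p(X)$ and
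\begin{align*}
g_{f-u_i}&\leq2\sum_{j=0}^m1_{K_j}g_{f-w_j}+o(1),\\
\lip_a[u_i]&\leq\sum_{j=0}^m1_{K_j}\big(\lip_a[w_j]+g_{f-w_j}\big)+o(1).
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $K_1,\dots,K_m$ are non-empty. For small $r>0$, the functions $\psi_j=(1-d(\cdot,K_j)/r)_+$, $1\leq j\leq m$, have disjoint supports. Put $\psi_0=1-\sum_{j\geq1}\psi_j$. Theorem A gives $v_{j,i}\in\LIP_b(X)$ with $v_{j,i}\to f-w_j$ and $\lip_a[v_{j,i}]\to g_{f-w_j}$ in $L^p(X)$ as $i\to\infty$. Let
\[
u_{j,i}=w_j+v_{j,i},\qquad u_i=\sum_{j=0}^m\psi_ju_{j,i}.
\]
All these functions are in $\LIP_b(X)$ and converge to $f$ in $L^p(X)$. Since $f-u_i=\sum_j\psi_j(f-u_{j,i})$, fact (c) gives
\[
g_{f-u_i}\leq\sum_{j=0}^m\psi_j\big(g_{f-w_j}+\lip_a[v_{j,i}]\big)+\sum_{j=0}^m\LIP[\psi_j](X)|f-u_{j,i}|.
\]
For $a,b\in X$ we have
\[
u_i(a)-u_i(b)=\sum_{j=0}^m\psi_j(a)\big(u_{j,i}(a)-u_{j,i}(b)\big)+\sum_{j=1}^m\big(\psi_j(a)-\psi_j(b)\big)\big(u_{j,i}(b)-u_{0,i}(b)\big),
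\]
and therefore
\[
\lip_a[u_i]\leq\sum_{j=0}^m\psi_j\big(\lip_a[w_j]+\lip_a[v_{j,i}]\big)+r^{-1}\sum_{j=1}^m|u_{j,i}-u_{0,i}|.
\]
Letting $i\to\infty$ gives both estimates with $\psi_j$ in place of $1_{K_j}$. As $r\to0$ we have $\psi_j\to1_{K_j}$ pointwise. Dominated convergence and a diagonal argument complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}, parts (1) and (2)]
Choose $w_j\in\LIP_b(X)$, $j\geq1$, with $\delta_f=\inf_jg_{f-w_j}$, and use finite Borel representatives of the gradients. Fix $\epsilon>0$ and a positive Borel function $\eta$ with $\|\eta\|_p\leq\epsilon$. Partition $X$ into Borel sets $A_j$ such that $g_{f-w_j}\leq\delta_f+\eta$ on $A_j$.

Let $S\subset X$ be Borel. By inner regularity there are compact sets $K_j\subset A_j\cap S$, $1\leq j\leq m$, such that the complement $K_0$ of their union satisfies $\|1_{S\cap K_0}g_f\|_p\leq\epsilon$. The functions of Lemma \ref{lem:glue} satisfy
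\begin{equation}\label{eq:onS}
1_Sg_{f-u_i}\leq2\cdot1_S\delta_f+2\eta+2\cdot1_{S\cap K_0}g_f+o(1).
\end{equation}
Taking $S=X$ and a diagonal sequence as $\epsilon\to0$ proves (2).

For (1), take $S=\{\delta_f=0\}$. Off $K_0$ we have $g_{u_i}\leq g_f+g_{f-u_i}\leq g_f+2\eta+o(1)$. On $K_0$ we have $g_{u_i}\leq\lip_a[u_i]\leq g_f+o(1)$. Together with \eqref{eq:onS}, this gives a diagonal sequence $f_i\to f$ with $1_Sg_{f-f_i}\to0$ in $L^p(X)$ and $g_{f_i}\leq g_f+o(1)$. Now apply Lemma \ref{lem:energy}.

The description of the norm closure follows from (2) and the inequality $\delta_f\leq g_{f-w}$.
\end{proof}

\subsection{Differentials}\label{sec:diff}

In this subsection $E$ has the RNP and $E^*$ is separable. We fix a compact set $A\subset X$ and a map $\varphi:A\to E$ with
\[
d(x,y)\leq\|\varphi(x)-\varphi(y)\|\leq Ld(x,y).
\]
For a curve $\gamma$ meeting $A$, the map $\varphi\circ\gamma$ extends from the compact set $\gamma^{-1}(A)$ to an $L$-Lipschitz curve in $E$. So it has a derivative $v_\gamma(t)\in E$, of norm at most $L$, for almost every $t\in\gamma^{-1}(A)$.

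We call a Borel map $\xi:A\to E^*$ a \emph{differential} of $h:X\to\R$ if, for $p$-a.e.\ $\gamma$, the function $h\circ\gamma$ is absolutely continuous and
\[
(h\circ\gamma)'(t)=\langle\xi(\gamma(t)),v_\gamma(t)\rangle\qquad\text{for almost every }t\in\gamma^{-1}(A).
\]
No uniqueness is claimed. By (b), we may change $\xi$ on a null set.

\begin{lemma}\label{lem:closure}
Let $h_n$ be Lipschitz functions with differentials $\xi_n$. Suppose that $\lip_a[h_n]\leq\bar g$ on $X$ and $\|\xi_n\|\leq\bar g$ on $A$, where $\bar g$ is Borel and $p$-integrable on balls. Suppose that $h_n\to h$ almost everywhere, where $h$ is absolutely continuous along $p$-a.e.\ curve. Then $h$ has a differential $\xi$ with $\|\xi\|\leq\limsup_n\|\xi_n\|$.
\end{lemma}

\begin{proof}
Let $(e_k)$ be dense in the unit ball of $E$. The maps $\big(2^{-k}\langle\xi_n,e_k\rangle/(1+\bar g)\big)_k$ are bounded in the Hilbert space $L^2(A;\ell_2)$. By Mazur's lemma, there are convex combinations $\tilde\xi_n$ of $\{\xi_l:l\geq n\}$ for which these maps converge almost everywhere. Hence $\tilde\xi_n(x)$ has a weak$^*$ limit $\xi(x)$ outside a Borel null set $N$. Put $\xi=0$ on $N$. The norm bound follows from weak$^*$ lower semicontinuity. The map $\xi$ is Borel because $E^*$ is separable and its closed balls are weak$^*$ closed.

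Let $\tilde h_n$ be the corresponding convex combinations of the $h_l$. For $p$-a.e.\ $\gamma$, the function $\bar g\circ\gamma$ is integrable, $\gamma^{-1}(N)$ is null, and $\tilde h_n\circ\gamma\to h\circ\gamma$ almost everywhere. Thus
\begin{equation}\label{eq:weak}
\int_I(\tilde h_n\circ\gamma)'\,dt\to\int_I(h\circ\gamma)'\,dt
\end{equation}
for all intervals $I$ with endpoints in a dense set. Since $|(\tilde h_n\circ\gamma)'|\leq\bar g\circ\gamma$, this extends to all measurable sets $I$. If $I\subset\gamma^{-1}(A)$, the left side of \eqref{eq:weak} equals $\int_I\langle\tilde\xi_n\circ\gamma,v_\gamma\rangle\,dt$. By dominated convergence it tends to $\int_I\langle\xi\circ\gamma,v_\gamma\rangle\,dt$. So $\xi$ is a differential of $h$.
\end{proof}

\begin{lemma}\label{lem:diff}
Every $f\in N^{1,p}(X)$ has a differential $\xi$ with $\|\xi\|\leq g_f$ almost everywhere on $A$.
\end{lemma}

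\begin{proof}
\textbf{Global Lipschitz bound:} Let $h:X\to\R$ be $1$-Lipschitz. Then $\bar h=h\circ\varphi^{-1}$ is $1$-Lipschitz on $\varphi(A)$. For $y,z\in\varphi(A)$, the Hahn--Banach theorem gives a $1$-Lipschitz affine function $a_{y,z}$ on $E$ which agrees with $\bar h$ at $y$ and $z$. If $S_n$ is a finite $1/n$-net of $\varphi(A)$, then
\[
a_n=\min_{y\in S_n}\max_{z\in S_n}a_{y,z}
\]
is $1$-Lipschitz and agrees with $\bar h$ on $S_n$. So $a_n\circ\varphi-h$ is $(L+1)$-Lipschitz and bounded by $2/n$ on $A$. Extend it to $X$ with the same bounds and add $h$. This gives $(L+2)$-Lipschitz functions $h_n$ with $h_n=a_n\circ\varphi$ on $A$ and $h_n\to h$ uniformly.

Split $A$ into finitely many Borel sets, on each of which $h_n$ equals one of the functions $a_{y,z}\circ\varphi$. Two Lipschitz functions of one variable have the same derivative almost everywhere on the set where they agree. Hence the linear parts of these $a_{y,z}$ form a differential of $h_n$ with norm at most $1$. By Lemma \ref{lem:closure} and scaling, every Lipschitz $h$ has a differential with norm at most $\LIP[h](X)$.

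\vskip.2cm\noindent
\textbf{Local Lipschitz bound:} Let $h$ be Lipschitz and $\epsilon>0$. Using a countable base of balls $B_j$, partition $A$ into Borel sets $A_j\subset B_j$ such that $\LIP[h](B_j)\leq\lip_a[h]+\epsilon$ on $A_j$. On $A_j$, use the differential given by the first step for a McShane extension of $h|_{B_j}$. This defines a differential of $h$ with norm at most $\lip_a[h]+\epsilon$.

\vskip.2cm\noindent
\textbf{Sobolev functions:} Take $f_n$ from Theorem A. Passing to a subsequence, we may assume that $f_n\to f$ and $\lip_a[f_n]\to g_f$ almost everywhere, and that $\sup_n\lip_a[f_n]\in L^p(X)$. Choose differentials with $\|\xi_n\|\leq\lip_a[f_n]+1/n$, and apply Lemma \ref{lem:closure} with $\bar g=1+\sup_n\lip_a[f_n]$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main}(1) and \ref{thm:target}(1)}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
As $X$ is separable, we may replace $E$ by a separable closed subspace. Then $E^*$ is separable. By inner regularity and scaling, it suffices to prove the first claim for $A$ and $\varphi$ as in Section \ref{sec:diff}.

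Let $\xi$ be given by Lemma \ref{lem:diff}. For $\zeta\in E^*$, let $w_\zeta\in\LIP_b(X)$ extend $\zeta\circ\varphi$. Then $\xi-\zeta$ is a differential of $f-w_\zeta$. By (b), the function $L\|\xi-\zeta\|1_A+g_{f-w_\zeta}1_{X\setminus A}$ is a $p$-weak upper gradient of $f-w_\zeta$. Hence
\begin{equation}\label{eq:linear}
g_{f-w_\zeta}\leq L\|\xi-\zeta\|\qquad\text{almost everywhere on }A.
\end{equation}
Taking the infimum over a countable dense set of $\zeta$ gives $\delta_f=0$ almost everywhere on $A$.

Now let $X\subset E$ and $\epsilon>0$. Choose a compact set $A$ with $\|1_{X\setminus A}g_f\|_p\leq\epsilon$, and let $\varphi$ be the inclusion, so that $L=1$. Take $w_\zeta=\chi\zeta$, where $\chi\in\LIP_b(X)$ equals $1$ near $A$. Then $\lip_a[w_\zeta]\leq\|\zeta\|$ on $A$. Put $\eta=\epsilon/(1+\mu(A))$. There are finitely many disjoint compact sets $K_j\subset A$ and $\zeta_j\in E^*$ such that $\|\xi-\zeta_j\|\leq\eta$ on $K_j$, and such that the complement $K_0$ of their union satisfies $\|1_{K_0}g_f\|_p\leq2\epsilon$.

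On $K_j$ we have $\|\zeta_j\|\leq g_f+\eta$ almost everywhere. So Lemma \ref{lem:glue} and \eqref{eq:linear} give $u_i\to f$ with
\[
g_{f-u_i}\leq2\eta1_A+2\cdot1_{K_0}g_f+o(1),\qquad\lip_a[u_i]\leq g_f+2\eta1_A+o(1).
\]
Take a diagonal sequence as $\epsilon\to0$ and apply Lemma \ref{lem:energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:target}(1)]
Fix $\epsilon\in(0,1)$. Choose a simple function $s$ with $\|f-s\|_p\leq\epsilon$, taking values in a finite-dimensional subspace $F\subset V$. Choose $\phi_1,\dots,\phi_N$ in the unit ball of $V^*$ such that $J=(\phi_1,\dots,\phi_N):V\to\ell_\infty^N$ satisfies $\|y\|\leq(1+\epsilon)\|Jy\|$ on $F$. Extend $(J|_F)^{-1}$ to a linear map $S:\ell_\infty^N\to V$ with $\|S\|\leq(1+\epsilon)^2\lambda(V)$. Since $SJs=s$, we have $\|SJf-f\|_p\leq(1+4\lambda(V))\epsilon$.

Apply Theorem A to each $\phi_k\circ f$, and call the approximations $u_{k,i}$. The maps $u_i=S(u_{1,i},\dots,u_{N,i})$ converge to $SJf$ in $L^p(X;V)$. As $g_{\phi_k\circ f}\leq g_f$, they satisfy
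\[
\lip_a[u_i]\leq\|S\|\max_k\lip_a[u_{k,i}]\leq(1+\epsilon)^2\lambda(V)g_f+o(1).
\]
A diagonal argument finishes the proof. If $\lambda(V)=1$, Lemma \ref{lem:energy} shows that $g_{f_i}$ and $\lip_a[f_i]$ converge to $g_f$.
\end{proof}

\section{Proof of Sharpness}\label{sec:sharp}

\subsection{Cubes and families of curves}\label{sec:cubes}

Let $F_n$, $n\geq1$, be non-zero finite-dimensional subspaces of a Banach space, and let $\ell_n>0$ be summable. Let $B_n$ be the closed ball of radius $\ell_n$ in $F_n$. Equip $Z=\prod_nB_n$ with the product $\nu$ of the normalized Lebesgue measures. The map $q(z)=\sum_nz_n$ is continuous on $Z$. We call the compact set $Q=q(Z)$ the \emph{cube} with data $(F_n,\ell_n)$. Put
\begin{equation}\label{eq:hn}
h_n=\frac{2^{-n}\ell_n}{\dim F_n},\qquad Z_n=\{z\in Z:\|z_n\|\leq\ell_n-h_n\}.
\end{equation}
By Bernoulli's inequality $\nu(Z_n)\geq1-2^{-n}$. Adding a fixed vector of $F_n$, of norm at most $h_n$, to the coordinate $z_n$ maps $Z_n$ into $Z$ and preserves measure.

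\begin{lemma}\label{lem:test}
Let $\Omega$ be a compact metric space with a probability measure $P$ of full support. Let $\Theta:\Omega\to X$ be a continuous surjection and $\mu=\Theta_*P$. Let $W\subset\Omega$ be closed, and let $\Psi_s:W\to\Omega$, $0\leq s\leq h$, be jointly continuous with $(\Psi_s)_*(P|_W)\leq P$. Suppose that each curve $s\mapsto\Theta(\Psi_s\alpha)$ is $\Lambda$-Lipschitz. Then every continuous $v\in N^{1,p}(X;V)$ satisfies
\[
\int_W\|v(\Theta\Psi_h\alpha)-v(\Theta\Psi_0\alpha)\|\,dP(\alpha)\leq\Lambda h\int_Xg_v\,d\mu.
\]
\end{lemma}

\begin{proof}
If $g$ is an upper gradient of $v$, the integrand is at most $\Lambda\int_0^hg(\Theta\Psi_s\alpha)\,ds$. Fubini's theorem gives the estimate with $g$ in place of $g_v$. Now use (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:james}]
Let $E$ be the James space. It is not reflexive and $E^{**}$ is separable, so $E$ and $E^*$ have the RNP. Let $X=Q$ and $\mu=q_*\nu$, where $\ell_n=2^{-n}$ and the $F_n$ increase and have dense union.

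Use Section \ref{sec:diff} with $A=X$. The pairs $(f,\xi)$ in which $f\in N^{1,p}(X)$ and $\xi$ is a $p$-integrable differential of $f$ form a linear subspace of the separable space $L^p(X)\times L^p(X;E^*)$. Since $g_f\leq\|\xi\|$, the map $(f,\xi)\mapsto f$ into $N^{1,p}(X)$ is bounded. It is onto by Lemma \ref{lem:diff}. So $N^{1,p}(X)$ is separable.

Let $\zeta\in E^*$ and let $v\in F_n$ be a unit vector. Apply Lemma \ref{lem:test} with $W=Z_n$ and $h=h_n$, where $\Psi_s$ adds $sv$ to $z_n$. This gives $\nu(Z_n)|\zeta(v)|\leq\int g_\zeta\,d\mu$. Letting $n\to\infty$ and varying $v$, we get $\|\zeta\|\leq\|\zeta\|_{N^{1,p}(X)}\leq2\|\zeta\|$. Thus $N^{1,p}(X)$ contains a copy of the non-reflexive space $E^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2) when $E^*$ fails the RNP}\label{sec:dual}

Some separable subspace of $E$ has a non-separable dual. Write it as $\R e\oplus H$, where $\|e\|=1$ and $H$ is a closed hyperplane. Then $H^*$ is non-separable too.

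\vskip.2cm\noindent
\textbf{A tree of functionals:} The unit ball $B_{H^*}$ contains an uncountable set $\Phi$ whose points have mutual distances greater than some $c>0$. Fix a metric for the weak$^*$ topology of $B_{H^*}$, which is compact. After keeping only the condensation points in $\Phi$, we may assume that $\Phi$ has no weak$^*$ isolated points.

For finite binary words $b$, we choose closed balls $U_b$ in this metric, centred in $\Phi$ and of radius at most $2^{-|b|}$. We also choose unit vectors $v_b\in H$, so that $U_{b0},U_{b1}\subset U_b$ and
\begin{equation}\label{eq:tree}
(\phi-\phi')(v_b)\geq c\qquad\text{for all }\phi\in U_{b1},\ \phi'\in U_{b0}.
\end{equation}
Indeed, the interior of $U_b$ contains two points of $\Phi$. Some unit vector separates them by more than $c$, and we take small balls about them.

For $\sigma\in\Delta=\{0,1\}^{\N}$, let $\phi_\sigma$ be the common point of the balls $U_{\sigma|n}$, where $\sigma|n=\sigma_1\cdots\sigma_n$. The map $\sigma\mapsto\phi_\sigma$ is weak$^*$ continuous.

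\vskip.2cm\noindent
\textbf{The space and the function:} Let $Q\subset H$ be the cube with $F_n={\rm span}\{v_b:|b|=n-1\}$ and $\ell_n=2^{-n}$. Choose $\epsilon_n>0$ with $\epsilon_{n+1}\leq\epsilon_n/3$ and $\omega(\epsilon_n)\leq h_n/n$. Give $\Delta$ the uniform product measure, and let $P$ be its product with $\nu$ on $\Omega=\Delta\times Z$. Define
\[
\Theta(\sigma,z)=\Big(\sum_n\sigma_n\epsilon_n\Big)e+q(z),\qquad X=\Theta(\Omega),\qquad\mu=\Theta_*P.
\]
Then $X$ is naturally homeomorphic to $\Delta\times Q$, and $f(\Theta(\sigma,z))=\phi_\sigma(q(z))$ defines a continuous function. Along any curve in $X$ the coordinate $\sigma$ is constant. So $1$ is an upper gradient of $f$.

\vskip.2cm\noindent
\textbf{The lower bound:} Let $u$ and $M$ be as in the theorem. On $W=\Delta\times Z_n$, let $\Psi_s$ add $sv_{\sigma|(n-1)}$ to $z_n$, for $0\leq s\leq h_n$. Lemma \ref{lem:test} applies with $\Lambda=1$. Let $D(\sigma,z)$ be the increment of $f-u$ along the corresponding curve.

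Let $\sigma'$ be $\sigma$ with its $n$th digit changed. The curves starting from $(\sigma,z)$ and $(\sigma',z)$ are translates of each other by $\pm\epsilon_ne$. So \eqref{eq:tree} gives
\[
|D(\sigma,z)|+|D(\sigma',z)|\geq ch_n-2M\omega(\epsilon_n)\geq(c-2M/n)h_n.
\]
The map $\sigma\mapsto\sigma'$ preserves measure. Integrating over $W$, we obtain $2\int g_{f-u}\,d\mu\geq\nu(Z_n)(c-2M/n)$. Let $n\to\infty$. \qed

\begin{remark}\label{rmk:hilbert}
The same argument works with $H=\ell_2$, if $\phi_\sigma$ is replaced by the diagonal operator with entries $\sigma_n$ and $v_b$ is the $(|b|+1)$st basis vector. It gives a compact subset $X$ of a Hilbert space on which Lipschitz maps are not dense in norm in $N^{1,p}(X;\ell_2)$. Real-valued Lipschitz functions are dense in norm there, by Theorem \ref{thm:main}(1). This settles another question raised after \cite[Theorem 1.8]{GIZ}.
\end{remark}

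\subsection{Proof of Theorem \ref{thm:main}(2) when $E$ fails the RNP}

There are $c>0$ and a non-empty closed convex subset $K$ of the unit ball of $E$, all of whose slices have diameter greater than $12c$.

\begin{lemma}\label{lem:HM}
If $F\subset E$ is a finite-dimensional subspace, then $K$ is the closed convex hull of $\{y\in K:d(y,F)>2c\}$.
\end{lemma}

\begin{proof}
Otherwise, by the Hahn--Banach theorem, some slice $S=\{y\in K:\phi(y)>\alpha\}$ lies within distance $2c$ of $F$. Then $S$ is covered by finitely many closed balls of radius $3c$. Let $\tilde K$ be the weak$^*$ closure of $K$ in $E^{**}$. The set $\tilde S=\{y\in\tilde K:\langle y,\phi\rangle>\alpha\}$ lies in the weak$^*$ closure of $S$. Hence it is covered by the corresponding balls of $E^{**}$, which are weak$^*$ closed.

By the Krein--Milman theorem, $\tilde S$ contains an extreme point $y_0$ of $\tilde K$. Remove from $\tilde S$ those balls which miss $y_0$. What remains is a weak$^*$ neighbourhood of $y_0$ in $\tilde K$, of diameter at most $12c$. By Choquet's lemma, the open slices containing an extreme point of a compact convex set form a neighbourhood base at that point. So this neighbourhood contains a weak$^*$ open slice of $\tilde K$. Its intersection with $K$ is a slice of diameter at most $12c$, a contradiction.
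\end{proof}

A \emph{$K$-polygon} is a continuous map $\gamma:[0,1]\to E$ with $\gamma(0)=0$ and finitely many affine pieces, whose velocities lie in $K$.

\begin{lemma}\label{lem:zigzag}
Let $\gamma$ be a $K$-polygon, $F\subset E$ a finite-dimensional subspace, and $\epsilon>0$. There is a $K$-polygon $\tilde\gamma$ with $\|\tilde\gamma-\gamma\|_\infty\leq\epsilon$, whose velocities have distance greater than $2c$ from $F$, and for which $\tilde\gamma(s)-\tilde\gamma(t)\notin F$ whenever $s\neq t$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:HM}, each velocity of $\gamma$ is within $\epsilon/4$ of a convex combination $\sum_j\alpha_jy_j$ with $y_j\in K$ and $d(y_j,F)>2c$. Divide each affine piece into intervals of length at most $\epsilon/8$. On each of them, move with velocity $y_j$ for the fraction $\alpha_j$ of the time. This gives a $K$-polygon $\beta$ with $\|\beta-\gamma\|_\infty\leq\epsilon/2$.

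By Lemma \ref{lem:HM} again, some $e\in K$ lies outside the span $F'$ of $F$ and the image of $\beta$. Put $\tilde\gamma(t)=(1-\theta)\beta(t)+\theta te$ with $\theta>0$ small. Then $\tilde\gamma(s)-\tilde\gamma(t)$ equals $\theta(s-t)e$ modulo $F'$. The other requirements hold for small $\theta$.
\end{proof}

\noindent\textbf{The space:} Start with any $K$-polygon $\gamma_0$, with $F_0=\{0\}$ and $\epsilon_0=1$. At step $n\geq1$ make the following choices, in order.
\begin{enumerate}
\item Obtain $\gamma_n$ from Lemma \ref{lem:zigzag} applied to $\gamma_{n-1}$, $F_{n-1}$ and $\epsilon_{n-1}$. Let $N_n$ be its number of affine pieces, and put $r_n=1/(nN_n)$.
\item Put $a_n=\min\{d(\gamma_n(s)-\gamma_n(t),F_{n-1}):|s-t|\geq1/n\}$, which is positive.
\item Let $F_n$ be the span of $F_{n-1}$ and the image of $\gamma_n$. Put $\ell_n=\min\{\epsilon_{n-1},a_n,cr_n\}/10$, and define $h_n$ by \eqref{eq:hn}.
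\item Choose $0<\epsilon_n\leq\ell_n$ with $\omega(4\epsilon_n)\leq h_n/n$.
\end{enumerate}
Both $\ell_n$ and $\epsilon_n$ decrease by a factor of at least $10$ at each step. So $\gamma_n$ converges to a $1$-Lipschitz curve $\gamma$, and $\|\gamma-\gamma_n\|_\infty\leq2\epsilon_n$. Let $Q$ be the cube with data $(F_n,\ell_n)$. On $\Omega=[0,1]\times Z$, let $P$ be the product of Lebesgue measure and $\nu$. Define
\[
\Theta(t,z)=\gamma(t)+q(z),\qquad X=\Theta(\Omega),\qquad\mu=\Theta_*P.
\]

\vskip.2cm\noindent
\textbf{The function:} Every point of $Q$ is within $\sum_{k\geq n}\ell_k\leq2\ell_n$ of $F_{n-1}$. Hence
\begin{equation}\label{eq:sep}
\|\Theta(s,z)-\Theta(t,z')\|\geq d(\gamma_n(s)-\gamma_n(t),F_{n-1})-8\ell_n.
\end{equation}
If $|s-t|\geq1/n$, the right side is at least $a_n-8\ell_n>0$. So $\pi(\Theta(t,z))=t$ is a well-defined function on $X$. It is continuous because $\Omega$ is compact. Put $f=c\pi$.

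We check that $1$ is an upper gradient of $f$. If $t-s=r_n$ and $\gamma_n$ is affine on $[s,t]$, the right side of \eqref{eq:sep} is at least $2cr_n-8\ell_n\geq cr_n$. Let $\beta$ be a curve in $X$ along which $\pi$ goes from $a$ to $b>a$. Consider the first times at which $\pi\circ\beta$ takes the values $a+kr_n\leq b$, $k=0,1,\dots$. These times increase with $k$. The polygon $\gamma_n$ is affine on all but at most $N_n-1$ of the intervals between consecutive values. Therefore
\[
\len(\beta)\geq cr_n\Big(\frac{b-a}{r_n}-N_n\Big)=c(b-a)-\frac cn.
\]
Letting $n\to\infty$ gives $\len(\beta)\geq c(b-a)$, as required.

\vskip.2cm\noindent
\textbf{The lower bound:} Let $W=[0,1-h_n]\times Z_n$. For $0\leq s\leq h_n$, let $\Psi_s$ replace $t$ by $t+s$ and $z_n$ by $z_n-\gamma_n(t+s)+\gamma_n(t)$. The shift of $z_n$ lies in $F_n$, has norm at most $h_n$, and does not depend on $z$. By Fubini's theorem, $(\Psi_s)_*(P|_W)\leq P$. Moreover,
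\[
\Theta(\Psi_s(t,z))=\Theta(t,z)+(\gamma-\gamma_n)(t+s)-(\gamma-\gamma_n)(t).
\]
This curve is $2$-Lipschitz in $s$, and its endpoints are at distance at most $4\epsilon_n$. Along it $f$ increases by $ch_n$, while a function $u$ as in the theorem changes by at most $M\omega(4\epsilon_n)\leq Mh_n/n$. Lemma \ref{lem:test} gives $2\int g_{f-u}\,d\mu\geq P(W)(c-M/n)$. Since $P(W)\to1$, the proof of Theorem \ref{thm:main} is complete. \qed

\subsection{Proof of Theorem \ref{thm:target}(2) and optimality in Theorem \ref{thm:defect}}\label{sec:target}

Choose $0<\lambda_m<\lambda(V)$ with $\lambda_m\to\lambda(V)$. There are finite-dimensional spaces $F_m\subset G_m$ and operators $T_m:F_m\to V$ of norm $1$ which have no extension to $G_m$ of norm at most $\lambda_m$. Put $V_m=T_m(F_m)$. Choose $\phi_k$ in the unit ball of $V^*$ such that
\begin{equation}\label{eq:norming}
\|y\|=\limsup_{k\to\infty}|\phi_k(y)|
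\end{equation}
on the closed span of the $V_m$. For instance, list a countable norming set with infinitely many repetitions. Write $J_N=(\phi_1,\dots,\phi_N):V\to\ell_\infty^N$.

\vskip.2cm\noindent
\textbf{The space and the map:} Let $Q\subset V$ be the cube with data $(V_m,2^{-m})$. Equip $I=\prod_k[-2^{-k},2^{-k}]$ with the product $\tau$ of the probability densities $\tau_k(t)=4^k(2^{-k}-|t|)_+$. Note that $\int|\tau_k'|\,dt=2^{k+1}$. Let $X=Q\times I$ and $\mu=q_*\nu\times\tau$. Define
\[
x_k(y,t)=\phi_k(y)+t_k,\qquad d(a,a')=\sup_k\min\{|x_k(a)-x_k(a')|,4^{-k}\},\qquad f(y,t)=y.
\]
By \eqref{eq:norming},
\begin{equation}\label{eq:limsup}
\|f(a)-f(a')\|=\limsup_{k\to\infty}|x_k(a)-x_k(a')|.
\end{equation}
So $d$ separates points. It is continuous for the product topology, which is compact, and hence it induces that topology. Each $x_k$ is $1$-Lipschitz on sets of diameter less than $4^{-k}$, so it has upper gradient $1$. By \eqref{eq:limsup}, $f$ has upper gradient $1$ too.

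\vskip.2cm\noindent
\textbf{Averaged derivatives:} Fix $m$. Choose a smooth function $\rho$ on $V_m$, supported in the interior of $B_m$, with $0\leq\rho\leq1+1/m$ and $\int\rho(z_m)\,d\nu=1$. Let $v$ be a linear combination of $f$ and a Lipschitz map $X\to V$. For $w\in V_m$ and $b\in\R^N$, define the Bochner integral
\[
D_v(w,b)=-\int v(q(z),t)\Big(\partial_w\rho(z_m)+\rho(z_m)\sum_{k=1}^Nb_k\frac{\tau_k'(t_k)}{\tau_k(t_k)}\Big)\,d\nu\,d\tau.
\]
It is linear in $v$ and in $(w,b)$. Put $b_k=0$ for $k>N$. We claim that for every Lipschitz $u:X\to V$,
\begin{gather}
\|D_v(w,b)\|\leq\Big(1+\frac1m\Big)\sup_k|\phi_k(w)+b_k|\int g_v\,d\mu,\label{eq:D1}\\
D_f(w,b)=w,\qquad\|D_u(w,0)-w\|\leq C_m\|w\|\,\|u-f\|_{L^1},\label{eq:D2}\\
\lim_{N\to\infty}D_u(w,-J_Nw)=0,\label{eq:D3}
\end{gather}
where $C_m=\sup\|d\rho\|$.

To prove this, freeze all variables other than $(z_m,t_1,\dots,t_N)$. The remaining integral is $-\int v\,\partial_{(w,b)}R$, taken with respect to a multiple of Lebesgue measure, where $R=\rho(z_m)\tau_1(t_1)\cdots\tau_N(t_N)$. The function $R$ is Lipschitz and vanishes outside the convex set $B_m\times\prod_{k\leq N}[-2^{-k},2^{-k}]$.

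A segment in this set with direction $(w,b)$ gives a curve in $X$, along which $x_k$ has constant velocity $\phi_k(w)+b_k$. This curve is $\Lambda$-Lipschitz for $\Lambda=\sup_k|\phi_k(w)+b_k|$, and $v$ is Lipschitz along it. Let $\psi\in V^*$ have norm $1$, and let $g\in L^p(X)$ be an upper gradient of $v$. By Lebesgue differentiation on almost every segment, $|\partial_{(w,b)}(\psi\circ v)|\leq\Lambda g$ almost everywhere on $\{R>0\}$. Integration by parts and (a) give \eqref{eq:D1}. Integration by parts also gives $D_f(w,b)=w$, and the rest of \eqref{eq:D2} follows from the definition of $D_{u-f}(w,0)$.

If $b=-J_Nw$, then $x_1,\dots,x_N$ are constant along each segment. Its image in $X$ therefore has diameter at most $4^{-N}$. Since $\partial_{(w,b)}R$ has integral zero on every line with direction $(w,b)$, we may subtract from $u$ a constant on each segment. This gives
\[
\|D_u(w,-J_Nw)\|\leq\LIP[u](X)\,4^{-N}\big(C_m+2^{N+2}\big)\|w\|,
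\]
which proves \eqref{eq:D3}.

\vskip.2cm\noindent
\textbf{The constant $\lambda(V)$:} Let $u$ be Lipschitz, and define $S_N:\ell_\infty^N\to V$ by $S_Nb=D_u(0,b)$. By \eqref{eq:D1}, $\|S_N\|\leq(1+1/m)\int g_u\,d\mu$. For $w\in V_m$ we have $S_NJ_Nw=D_u(w,0)-D_u(w,-J_Nw)$. Since $V_m$ is finite-dimensional, \eqref{eq:D2} and \eqref{eq:D3} give
\[
\limsup_{N\to\infty}\|S_NJ_NT_m-T_m\|\leq C_m\|u-f\|_{L^1}.
\]
By the Hahn--Banach theorem, applied to each coordinate, $J_NT_m$ extends to an operator $U_N:G_m\to\ell_\infty^N$ of norm at most $1$. Fix a linear projection $\Pi_m:G_m\to F_m$. Then $S_NU_N+(T_m-S_NJ_NT_m)\Pi_m$ is an extension of $T_m$ to $G_m$, so its norm exceeds $\lambda_m$. Letting $N\to\infty$, we get
\[
\lambda_m\leq\Big(1+\frac1m\Big)\int g_u\,d\mu+C_m\|\Pi_m\|\,\|u-f\|_{L^1}.
\]
Apply this to $u=f_i$, and let first $i\to\infty$ and then $m\to\infty$. This proves Theorem \ref{thm:target}(2). In particular, if $\lambda(V)>1$, then $f$ is not a limit in energy of Lipschitz maps.

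\vskip.2cm\noindent
\textbf{The constant $2$:} Take $V=\R$, and let every $\phi_k$ be the identity. Write $\mathbf 1=(1,\dots,1)\in\R^N$. For Lipschitz $u$, linearity and \eqref{eq:D2} give
\[
D_{f-u}(1,-2\cdot\mathbf 1)=1+D_u(1,0)-2D_u(1,-\mathbf 1).
\]
For this direction the supremum in \eqref{eq:D1} equals $1$. Letting $N\to\infty$ and using \eqref{eq:D1}--\eqref{eq:D3}, we obtain
\[
\Big(1+\frac1m\Big)\int g_{f-u}\,d\mu\geq2-C_m\|u-f\|_{L^1}.
\]
Hence $\liminf_i\int g_{f-f_i}\,d\mu\geq2$ whenever $f_i$ are Lipschitz and $f_i\to f$ in $L^1(X)$. Since $\delta_f\leq g_f\leq1$ and $\mu(X)=1$, no constant smaller than $2$ is possible in Theorem \ref{thm:defect}(2). \qed

\begin{thebibliography}{99}

\bibitem{ACD} L. Ambrosio, M. Colombo and S. Di Marino, \emph{Sobolev spaces in metric measure spaces: reflexivity and lower semicontinuity of slope}, Adv. Stud. Pure Math. 67 (2015), 1--58.

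\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces}, Rev. Mat. Iberoam. 29 (2013), 969--996.

\bibitem{AILP} L. Ambrosio, T. Ikonen, D. Lu\v{c}i\'c and E. Pasqualetto, \emph{Metric Sobolev spaces I: equivalence of definitions}, arXiv:2404.11190.

\bibitem{BL} Y. Benyamini and J. Lindenstrauss, \emph{Geometric Nonlinear Functional Analysis, Vol. 1}, Amer. Math. Soc., 2000.

\bibitem{Che} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999), 428--517.

\bibitem{DU} J. Diestel and J. J. Uhl, \emph{Vector Measures}, Amer. Math. Soc., 1977.

\bibitem{EB} S. Eriksson-Bique, \emph{Density of Lipschitz functions in energy}, arXiv:2012.01892.

\bibitem{EBP} S. Eriksson-Bique and P. Poggi-Corradini, \emph{Density of continuous functions in Sobolev spaces with applications to capacity}, arXiv:2303.00649.

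\bibitem{EBS} S. Eriksson-Bique and E. Soultanis, \emph{Curvewise characterizations of minimal upper gradients and the construction of a Sobolev differential}, arXiv:2102.08097.

\bibitem{GIZ} M. Garc\'ia-Bravo, T. Ikonen and Z. Zhu, \emph{Extensions and approximations of Banach-valued Sobolev functions}, arXiv:2208.12594.

\bibitem{Gru} B. Gr\"unbaum, \emph{Projection constants}, Trans. Amer. Math. Soc. 95 (1960), 451--465.

\bibitem{HKST} J. Heinonen, P. Koskela, N. Shanmugalingam and J. T. Tyson, \emph{Sobolev Spaces on Metric Measure Spaces}, Cambridge University Press, 2015.

\bibitem{HM} R. E. Huff and P. D. Morris, \emph{Geometric characterizations of the Radon--Nikod\'ym property in Banach spaces}, Studia Math. 56 (1976), 157--164.

\bibitem{Lin} J. Lindenstrauss, \emph{Extension of compact operators}, Mem. Amer. Math. Soc. 48 (1964).

\bibitem{Lin2} J. Lindenstrauss, \emph{On nonlinear projections in Banach spaces}, Michigan Math. J. 11 (1964), 263--287.

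\bibitem{OF} A. G. O'Farrell, \emph{An example on Sobolev space approximation}, Bull. London Math. Soc. 29 (1997), 470--474.

\bibitem{PR} E. Pasqualetto and T. Rajala, \emph{Vector calculus on weighted reflexive Banach spaces}, arXiv:2306.03684.

\bibitem{Sav} G. Savar\'e, \emph{Sobolev spaces in extended metric-measure spaces}, arXiv:1911.04321.

\bibitem{Sha} N. Shanmugalingam, \emph{Newtonian spaces: an extension of Sobolev spaces to metric measure spaces}, Rev. Mat. Iberoam. 16 (2000), 243--279.

\bibitem{Ste} C. Stegall, \emph{The Radon--Nikod\'ym property in conjugate Banach spaces}, Trans. Amer. Math. Soc. 206 (1975), 213--223.

\end{thebibliography}

\end{document}
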